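\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ran}{ran}

\begin{document}
\title{How many zero modes can a gauge field support?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the index theorem, a gauge field in four dimensions whose Dirac operator has $n_+$ and $n_-$ zero modes of the two chiralities has action at least $8\pi^2|n_+-n_-|$. We prove that the action is in fact at least $8\pi^2(n_++n_-)$. No field equation is assumed, the rank is arbitrary, and equality holds exactly for direct sums of an instanton and an anti-instanton. The bound persists when small eigenvalues are counted along with the zero modes, and in this form its constant is optimal even for ordinary magnetic fields. As an application we determine the min-max values of the Yang--Mills action on the four-sphere for families of unrestricted rank. The proof rests on an identity in which the conformal factor used for a single zero mode is replaced by a matrix.
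\end{abstract}

\maketitle

\section{Introduction}

A Dirac operator coupled to a gauge field can have a zero mode for two reasons. The mode may be forced by topology, like the one that 't~Hooft \cite{tH} found in the field of an instanton. Or it may be an accident of the particular field, like the zero modes of Loss and Yau \cite{LY}, which cause the collapse of an atom with large nuclear charge \cite{FLL}. In Euclidean field theory the two kinds count equally, since the order to which the fermionic determinant vanishes at zero mass is the total number of zero modes; see \cite{Fry} for the part this number plays in quantum electrodynamics. The index theorem accounts for the first kind only. Our subject is the total number, in the dimension of Euclidean space-time.

Let $A=(A_1,\dots,A_4)$ be a vector potential on $\R^4$ with values in the Hermitian $m\times m$ matrices. Its field strength is
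$$
F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu-i[A_\mu,A_\nu]\,,\qquad |F|^2=\sum_{\mu<\nu}\tr F_{\mu\nu}^2\,,
$$
and $\int|F|^2dx$ is its action. For $m=1$ we speak of a magnetic field. A zero mode is a solution of
\begin{equation}\label{zeromode}
D_A\psi:=\gamma\cdot(-i\nabla-A)\psi=0\,,
\end{equation}
where the $\gamma_\mu$ are Hermitian $4\times4$ matrices with $\gamma_\mu\gamma_\nu+\gamma_\nu\gamma_\mu=2\delta_{\mu\nu}$. Let $S^\pm$ be the eigenspace of $-\gamma_1\gamma_2\gamma_3\gamma_4$ with eigenvalue $\pm1$, and let $n_\pm$ be the number of linearly independent zero modes with values in $S^\pm\otimes\C^m$. We write $F=F^++F^-$ for the decomposition into self-dual and anti-self-dual parts.

The equation and the action are conformally invariant, so one may equally work on the unit sphere $\Sp^4$ and let $A$ be a unitary connection on a Hermitian vector bundle $E$. There the index theorem \cite{AS} reads
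\begin{equation}\label{index}
n_+-n_-=\frac1{8\pi^2}\int_{\Sp^4}\left(|F^+|^2-|F^-|^2\right).
\end{equation}
The topological bound of Belavin, Polyakov, Schwartz and Tyupkin \cite{BPST} can therefore be written as
\begin{equation}\label{bpst}
\int_{\Sp^4}|F|^2\ge 8\pi^2\,|n_+-n_-|\,.
\end{equation}
Equality holds for instantons ($F^-=0$) and for anti-instantons ($F^+=0$). For a magnetic field the right side vanishes and \eqref{bpst} is empty. Nor does the index control $n_++n_-$ in general, since Atiyah and Jones \cite{AJ} showed that this sum is unbounded among fields of a fixed topological charge. The situation is simpler in two dimensions, where by the theorem of Aharonov and Casher \cite{AC} a magnetic field $B$ has at most $(2\pi)^{-1}\int|B|\,dx$ zero modes, and the constant is optimal.

Much more is known about the size a field must have in order to support \emph{one} zero mode. Frank and Loss \cite{FL} proved lower bounds on the $L^{d/2}$ norm of such a magnetic field in every dimension $d\ge3$, by combining an improved diamagnetic inequality with Sobolev's inequality. For $d=4$ their bound is $\int|F|^2dx\ge12\pi^2$. They later found the corresponding criterion in terms of $\|A\|_d$, which is sharp in odd dimensions \cite{FL2}. The sharp bound on the field for $d=3$ is due to Wang and Zhang \cite{WZ}; see \cite{WZ2} for higher dimensions and \cite{JB} for closed manifolds.

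To count zero modes, the usual procedure is to square the Dirac operator and apply the Cwikel--Lieb--Rozenblum inequality. This was done for the Pauli operator in \cite{BE,BEL}, and for the index and nullity of Yang--Mills connections in \cite{GKS2}. On spinors of positive chirality one has
$$
D_A^2=(-i\nabla-A)^2-\sigma\cdot B\,,
$$
where $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices and
\begin{equation}\label{defB}
B=(F_{23}+F_{14},\ F_{31}+F_{24},\ F_{12}+F_{34})\,,\qquad \sum_j\tr B_j^2=2|F^+|^2\,.
\end{equation}
For a magnetic field this gives $n_+\le 2L\int|F^+|^2dx$, with $L$ the constant in that inequality. The case of one bound state shows that $L\ge 3/(32\pi^2)$. Hence this argument cannot produce the constant that appears in \eqref{index}.

We shall prove that each of the two terms on the left of \eqref{index} is nevertheless bounded by the corresponding term on the right.

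\begin{theorem}\label{flat}
Let $A\in L^4(\R^4)$ take values in the Hermitian $m\times m$ matrices and assume that $F\in L^2(\R^4)$. Let $n_\pm$ count the weak solutions of \eqref{zeromode} that belong to $L^p(\R^4)$ for some $4/3<p<\infty$. Then
\begin{equation}\label{count}
n_+\le\frac1{8\pi^2}\int|F^+|^2\,,\qquad n_-\le\frac1{8\pi^2}\int|F^-|^2\,,
\end{equation}
and consequently
\begin{equation}\label{total}
\int|F|^2\ge8\pi^2\,(n_++n_-)\,.
\end{equation}
For every integer $k\ge1$ there is such a field, with $m=4$ and $n_+=n_-=k$, for which equality holds.
\end{theorem}

Thus every zero mode, accidental or not, costs at least the action of one instanton. When $n_\pm=1$, the bound \eqref{count} can be obtained by the method of \cite{FL}. What is new is that the cost of several zero modes is additive.

Theorem \ref{flat} follows from a stronger statement on the sphere, which covers all topological charges and takes small eigenvalues into account. Let $\lambda_1^\pm\le\lambda_2^\pm\le\dots$ be the eigenvalues of $D_A^2$ on sections of $S^\pm\otimes E$, repeated according to multiplicity.

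\begin{theorem}\label{sphere}
Let $A$ be a smooth unitary connection on a Hermitian vector bundle $E$ over $\Sp^4$. Then
\begin{equation}\label{riesz}
n_\pm\le\sum_j\left(1-\tfrac32\lambda_j^\pm\right)_+\le\frac1{8\pi^2}\int_{\Sp^4}|F^\pm|^2\,.
\end{equation}
In particular, \eqref{count} and \eqref{total} hold. Moreover, the following are equivalent.
\begin{enumerate}
\item[(a)] The second inequality in \eqref{riesz} is an equality for one of the two signs.
\item[(b)] There is equality in \eqref{total}.
\item[(c)] $E$ is the orthogonal sum of two parallel subbundles $E_+$ and $E_-$, possibly of rank zero, such that $F^-=0$ on $E_+$ and $F^+=0$ on $E_-$.
\end{enumerate}
\end{theorem}

The equality cases therefore include all the instantons of Atiyah, Drinfeld, Hitchin and Manin \cite{ADHM}. No nonzero magnetic field satisfies (c). Even so, the constant in the eigenvalue bound cannot be lowered for magnetic fields.

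\begin{theorem}\label{abelian}
For every $\delta>0$ there is a smooth connection on the trivial line bundle over $\Sp^4$ such that $F^+\not\equiv0$ and
$$
\#\{j:\ \lambda_j^+<\delta\}\ge\frac{1-\delta}{8\pi^2}\int_{\Sp^4}|F^+|^2\,.
$$
\end{theorem}

The proof of \eqref{riesz} does not use the symmetry of the sphere. Let $M$ be a closed, connected Riemannian spin manifold of dimension four, with scalar curvature $R$ and trace-free Ricci tensor $r$. Its total $Q$-curvature
$$
Q(M)=\int_M\left(\frac{R^2}{48}-\frac{|r|^2}4\right)
$$
is a conformal invariant, and $Q(\Sp^4)=8\pi^2$. If the conformal Laplacian $-\Delta+R/6$ is positive definite, then its Green's function has a positive infimum, which we call $G_0$.

\begin{theorem}\label{manifold}
Assume that the conformal Laplacian of $M$ is positive definite. Then every smooth unitary connection on a Hermitian vector bundle over $M$ satisfies
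$$
n_\pm\,Q(M)\le\sum_j\left(Q(M)-\frac{3}{4G_0}\,\lambda_j^\pm\right)_+\le\int_M|F^\pm|^2\,.
$$
\end{theorem}

Our last result is an application to the Yang--Mills action itself. Inequality \eqref{bpst} identifies the minimum of the action at a given charge. For the Morse theory of the action \cite{AJ,Ta} one also wants to know how large it must become somewhere on a topologically nontrivial family of fields.

Let $P$ be a closed, connected manifold. By a \emph{family} over $P$ we mean a smooth Hermitian vector bundle over $P\times\Sp^4$, of any rank, with unitary connections $A_y$ on the slices $\{y\}\times\Sp^4$ that depend smoothly on $y$. The chiral Dirac operators of a family have an index in $K(P)$ \cite{AS}. By Bott periodicity it is the only obstruction to the bundle being stably a pull-back from $P$. For $\xi\in K(P)$ put
$$
\mathcal W(\xi)=\inf\ \max_{y\in P}\int_{\Sp^4}|F_{A_y}|^2\,,
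$$
where the infimum is over all families with index $\xi$. We compare this with the purely topological quantity
$$
n(\xi)=\min\ \max_{y\in P}\,\left(\dim\ker \Theta_y+\dim\coker \Theta_y\right),
$$
where the minimum is over all smooth homomorphisms $\Theta:V_1\to V_2$ of complex vector bundles over $P$ with $[V_1]-[V_2]=\xi$.

\begin{theorem}\label{minmax}
For every $P$ and every $\xi\in K(P)$ one has $\mathcal W(\xi)=8\pi^2\,n(\xi)$.
\end{theorem}

When $P$ is a point this is the sharp form of \eqref{bpst}. At charge $k$ the next level, $8\pi^2(|k|+2)$, is familiar from the work of Taubes \cite{Ta0} and from the gap theorem of Gursky, Kelleher and Streets \cite{GKS}. Theorem \ref{minmax} deals with all levels. Lower bounds on $n(\xi)$ come from the characteristic classes of Koschorke \cite{Ko}, which were used in \cite{AJ}.

Let us describe the idea of the proof. Sharp bounds for a single spinor $\psi$ are obtained, explicitly in \cite{Hi} and implicitly in \cite{FL}, by passing to a conformal metric adapted to $\psi$. One metric cannot be adapted to $N$ spinors $\psi_1,\dots,\psi_N$ at once. We use in its place the positive $N\times N$ matrix function $f$ that solves
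$$
\left(-\Delta+\frac R6\right)f_{jk}=\psi_j^*\psi_k\,.
$$
This choice is taken from the theory of instantons. If $A$ is an instanton and the $\psi_j$ are its zero modes, then $f$ is, up to normalization, the inverse of the quadratic matrix polynomial of the ADHM construction; see Corrigan and Goddard \cite{CG} and Osborn \cite{Os}. We show that the same matrix is useful for an arbitrary field and arbitrary spinors. The number $N$ enters through a Gauss--Bonnet formula for $f$. The derivatives of $f$ do not commute, and this produces a term of indefinite sign in the improved diamagnetic inequality. It also produces a positive term in the Gauss--Bonnet formula, and the latter has exactly the size needed to complete a square.

We begin with the Gauss--Bonnet formula, then prove the theorems, and close with some open problems. Two algebraic identities are proved in the appendix.


\section{A Gauss--Bonnet formula for matrices}\label{sec:gb}

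Greek indices run from $1$ to $4$, refer to a local oriented orthonormal frame on $M$, and are summed when repeated. For linear maps between Hermitian spaces we write $\langle G,G'\rangle=\re\tr G^*G'$ and $|G|^2=\langle G,G\rangle$. For tensors with such entries we also sum over all indices; the only exception is the norm of $F$ and $F^\pm$, which was defined above. Scalars are identified with multiples of the identity matrix.

Let $f$ be a smooth function on $M$ with values in the positive definite $N\times N$ matrices. For a matrix function $G$ put $\widehat G=f^{-1/2}Gf^{-1/2}$. We use the Hermitian matrices
$$
a_\mu=\widehat{\nabla_\mu f}\,,\qquad b_{\mu\nu}=\widehat{\nabla_\mu\nabla_\nu f}\,,\qquad s=a_\mu a_\mu\,,\qquad \ell=b_{\mu\mu}\,,\qquad H=\frac R6-\ell\,,
$$
and the tensor
\begin{equation}\label{defT}
T_{\mu\nu}=b_{\mu\nu}-a_\mu a_\nu-a_\nu a_\mu-\tfrac14\,\delta_{\mu\nu}\,(\ell-2s)\,,
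\end{equation}
which is symmetric in $\mu,\nu$ and satisfies $T_{\mu\mu}=0$.

The square root of $f$ never has to be differentiated. Indeed,
$$
\tr(\widehat G_1\cdots\widehat G_k)=\tr(f^{-1}G_1\cdots f^{-1}G_k)\,,
$$
so $\nabla_\nu$ of such a trace is the sum of the $k$ terms obtained by making the replacement
\begin{equation}\label{rule}
\widehat G_i\ \longrightarrow\ \widehat{\nabla_\nu G_i}-a_\nu\widehat G_i
\end{equation}
in one factor.

\begin{lemma}\label{gb}
For every such $f$,
\begin{equation}\label{eq:gb}
\frac34\int_M|H|^2=N\,Q(M)+\int_M\Big(\big|T-\tfrac12r\big|^2+\sum_{\mu<\nu}\big|[a_\mu,a_\nu]\big|^2\Big)\,.
\end{equation}
\end{lemma}

For $N=1$ this says that $Q(M)$ does not change when the metric is multiplied by $f^2$. Gursky \cite{Gu} combined that fact with Weitzenb\"ock formulas to obtain sharp curvature bounds. For general $N$ the computation is a form of the Bochner formula of Eells and Sampson \cite{EeSa} for maps into the space of positive matrices. The commutators have a favorable sign because this space has nonpositive curvature.

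\begin{proof}
Abbreviate $\beta=\tr(b_{\mu\nu}a_\mu a_\nu)$ and $w=\tr(a_\mu a_\nu a_\mu a_\nu)$; both are real. By \eqref{rule},
$$
\tfrac12\nabla_\nu\tr s=\tr(b_{\nu\mu}a_\mu)-\tr(a_\nu a_\mu a_\mu)\,.
$$
Using \eqref{rule} again, together with $\nabla_\nu\nabla_\nu\nabla_\mu f=\nabla_\mu\Delta f+\Ric_{\mu\nu}\nabla_\nu f$, we find
\begin{align*}
\nabla_\nu\tr(b_{\nu\mu}a_\mu)&=\tr\big(\widehat{\nabla_\mu\Delta f}\,a_\mu\big)+\Ric_{\mu\nu}\tr(a_\mu a_\nu)+|b|^2-2\beta\,,\\
\nabla_\nu\tr(a_\nu a_\mu a_\mu)&=\tr(\ell s)+2\beta-2|s|^2-w\,,\\
\nabla_\mu\tr(\ell a_\mu)&=\tr\big(\widehat{\nabla_\mu\Delta f}\,a_\mu\big)+|\ell|^2-2\tr(\ell s)\,.
\end{align*}
We subtract the second and third equations from the first and integrate. This gives
\begin{equation}\label{bochner}
0=\int_M\Big(\Ric_{\mu\nu}\tr(a_\mu a_\nu)+|b|^2-4\beta+\tr(\ell s)+2|s|^2+w-|\ell|^2\Big)\,.
\end{equation}
Expanding the squares, we have
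$$
|T|^2=|b|^2-4\beta+2|s|^2+2w-\tfrac14|\ell-2s|^2\,,\qquad \sum_{\mu<\nu}\big|[a_\mu,a_\nu]\big|^2=|s|^2-w\,.
$$
Hence \eqref{bochner} is the same as
\begin{equation}\label{bochner2}
\frac34\int_M|\ell|^2=\int_M\Big(\Ric_{\mu\nu}\tr(a_\mu a_\nu)+|T|^2+\sum_{\mu<\nu}\big|[a_\mu,a_\nu]\big|^2\Big)\,.
\end{equation}

The Einstein tensor $r_{\mu\nu}-\frac R4\delta_{\mu\nu}$ is divergence free, and $\nabla_\nu\tr a_\mu=\tr(b_{\mu\nu}-a_\mu a_\nu)$. Therefore
\begin{align*}
0&=\int_M\Big(r_{\mu\nu}-\frac R4\delta_{\mu\nu}\Big)\tr(b_{\mu\nu}-a_\mu a_\nu)\\
&=\int_M\Big(r_{\mu\nu}\tr T_{\mu\nu}+\Ric_{\mu\nu}\tr(a_\mu a_\nu)-\frac R4\tr\ell\Big)\,.
\end{align*}
We use this to eliminate the Ricci term from \eqref{bochner2}. Since
$$
\frac34|H|^2=\frac34|\ell|^2-\frac R4\tr\ell+\frac{NR^2}{48}\,,\qquad \big|T-\tfrac12r\big|^2=|T|^2-r_{\mu\nu}\tr T_{\mu\nu}+\frac N4|r|^2\,,
$$
the result is \eqref{eq:gb}.
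\end{proof}


\section{Proof of Theorem \ref{manifold}}\label{sec:identity}

Reversing the orientation exchanges the two signs, so we treat the upper one. From now on $\nabla$ also denotes the connection on spinors with values in $E$, and $D_A=-i\gamma_\mu\nabla_\mu$. In a suitable local frame of $S^+$ one has
\begin{equation}\label{gammas}
\gamma_2\gamma_3=\gamma_1\gamma_4=i\sigma_1\,,\qquad \gamma_3\gamma_1=\gamma_2\gamma_4=i\sigma_2\,,\qquad \gamma_1\gamma_2=\gamma_3\gamma_4=i\sigma_3
\end{equation}
on $S^+$. With $B$ as in \eqref{defB}, the Lichnerowicz formula \cite[Section II.8]{LM} on $S^+\otimes E$ is
\begin{equation}\label{lich}
D_A^2=\nabla^*\nabla+\frac R4-\sigma\cdot B\,.
\end{equation}

Let $\psi_1,\dots,\psi_N$ be smooth sections of $S^+\otimes E$ that are orthonormal in $L^2$. They need not solve any equation. We regard $\Psi=(\psi_1,\dots,\psi_N)$ at each point as a linear map from $\C^N$ to the fiber of $S^+\otimes E$, and we define $f$ by
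\begin{equation}\label{deff}
\left(-\Delta+\frac R6\right)f=\Psi^*\Psi\,.
\end{equation}
This matrix function is smooth and Hermitian. Since $\Psi^*\Psi\ge0$ and $\int_M\Psi^*\Psi=1$, its representation by the Green's function shows that
\begin{equation}\label{lowerf}
f\ge G_0>0\,.
\end{equation}
So the notation of Section \ref{sec:gb} applies. In addition we put
$$
v=\Psi f^{-1/2}\,,\qquad Y_\mu=(\nabla_\mu\Psi)f^{-1/2}\,,\qquad Z=\gamma_\mu Y_\mu=i(D_A\Psi)f^{-1/2}\,.
$$
Equation \eqref{deff} then states that $H=v^*v$.

Let $v_1,v_2:\C^N\to E_x$ be the two spinor components of $v$ at $x$. For $j=1,2,3$ we form the spin densities
\begin{equation}\label{defHK}
H_j=\sum_{\alpha,\alpha'=1}^2(\sigma_j)_{\alpha\alpha'}\,v_\alpha^*v_{\alpha'}\,,\qquad K_j=\sum_{\alpha,\alpha'=1}^2(\sigma_j)_{\alpha\alpha'}\,v_{\alpha'}v_\alpha^*\,.
\end{equation}
Both are Hermitian. The first equals $v^*\sigma_jv$ and acts on $\C^N$. The second acts on $E_x$ and satisfies $\langle v,\sigma\cdot B\,v\rangle=\sum_j\langle B_j,K_j\rangle$. We also need the Hermitian matrices
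\begin{equation}\label{defc}
(c_1,c_2,c_3)=-i\,\big([a_2,a_3]+[a_1,a_4],\ [a_3,a_1]+[a_2,a_4],\ [a_1,a_2]+[a_3,a_4]\big)\,.
\end{equation}

Finally, on spinor-valued one-forms we consider the orthogonal projection
$$
(\Pi\zeta)_\mu=\zeta_\mu-\tfrac14\gamma_\mu\gamma_\nu\zeta_\nu\,,\qquad |\Pi\zeta|^2=|\zeta|^2-\tfrac14|\gamma_\nu\zeta_\nu|^2\,.
$$
This is the projection behind the improved diamagnetic inequality in \cite{FL}; see also \cite{CGH}. We set
$$
X=\Pi\,(Y-2va)\,,\qquad\text{where}\quad (va)_\mu=va_\mu\,.
$$

\begin{lemma}\label{dirac}
With this notation,
$$
\int_M\Big(\sum_j\langle B_j,K_j\rangle+\frac34|Z|^2\Big)=\int_M\Big(|X|^2+\frac32|H|^2+\sum_j\langle H_j,c_j\rangle\Big)\,.
$$
\end{lemma}

\begin{proof}
Let $U=\gamma_\mu va_\mu$. We apply \eqref{lich} to $\Psi$, take the inner product with $\Psi f^{-1}$ and integrate by parts. Since $\nabla_\mu(\Psi f^{-1})=(Y_\mu-va_\mu)f^{-1/2}$, we obtain
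$$
\int_M\langle Z-U,Z\rangle=\int_M\Big(\langle Y-va,Y\rangle+\frac R4\tr H-\sum_j\langle B_j,K_j\rangle\Big)\,.
$$
On the other hand, $|va|^2=\tr(Hs)$, and so
\begin{align*}
|X|^2&=|Y-2va|^2-\tfrac14|Z-2U|^2\\
&=|Y|^2-4\langle va,Y\rangle+4\tr(Hs)-\tfrac14|Z|^2+\langle U,Z\rangle-|U|^2\,.
\end{align*}
When we eliminate $|Y|^2$ between these two equations, the terms $\langle U,Z\rangle$ cancel and we are left with
\begin{equation}\label{dirac1}
\int_M\Big(\sum_j\langle B_j,K_j\rangle+\frac34|Z|^2\Big)=\int_M\Big(|X|^2+3\langle va,Y\rangle+|U|^2-4\tr(Hs)+\frac R4\tr H\Big)\,.
\end{equation}

We have $H=\widehat{\Psi^*\Psi}$ and $\widehat{\nabla_\mu(\Psi^*\Psi)}=v^*Y_\mu+Y_\mu^*v$. Thus \eqref{rule} yields
$$
\nabla_\mu\tr(Ha_\mu)=2\langle va,Y\rangle+\tr\big(H(\ell-2s)\big)\,.
$$
Integrating and inserting $\ell=R/6-H$, we get
\begin{equation}\label{dirac2}
3\int_M\langle va,Y\rangle=\int_M\Big(3\tr(Hs)-\frac R4\tr H+\frac32|H|^2\Big)\,.
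\end{equation}
Moreover, by \eqref{gammas},
\begin{equation}\label{dirac3}
|U|^2=\tr(Hs)-\sum_{\mu<\nu}\tr\big(v^*\gamma_\mu\gamma_\nu v\,[a_\mu,a_\nu]\big)=\tr(Hs)+\sum_j\langle H_j,c_j\rangle\,.
\end{equation}
The lemma follows by substituting \eqref{dirac2} and \eqref{dirac3} into \eqref{dirac1}.
\end{proof}

The term $\sum_j\langle H_j,c_j\rangle$ vanishes for $N=1$ and has no sign otherwise. We control it with two pointwise identities, which are proved in Appendix \ref{algebra}:
\begin{equation}\label{alg1}
\sum_j|c_j|^2=\sum_{\mu<\nu}\big|[a_\mu,a_\nu]\big|^2
\end{equation}
and
\begin{equation}\label{alg2}
\sum_j|K_j|^2=\frac32|H|^2-\frac12\sum_j|H_j|^2\,.
\end{equation}

\begin{proposition}\label{main}
For any smooth orthonormal sections $\psi_1,\dots,\psi_N$ of $S^+\otimes E$,
\begin{multline}\label{eq:main}
\int_M|F^+|^2+\frac34\int_M\big|(D_A\Psi)f^{-1/2}\big|^2-N\,Q(M)\\
=\int_M\Big(|X|^2+\big|T-\tfrac12r\big|^2+\frac12\sum_j|B_j-K_j|^2+\sum_j\big|c_j+\tfrac12H_j\big|^2\Big)\,.
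\end{multline}
\end{proposition}

\begin{proof}
By \eqref{defB} and \eqref{alg2},
$$
|F^+|^2=\frac12\sum_j|B_j-K_j|^2+\sum_j\langle B_j,K_j\rangle-\frac34|H|^2+\frac14\sum_j|H_j|^2\,.
$$
Together with Lemma \ref{dirac} this gives
\begin{multline*}
\int_M\Big(|F^+|^2+\frac34|Z|^2\Big)\\
=\int_M\Big(|X|^2+\frac12\sum_j|B_j-K_j|^2+\frac34|H|^2+\sum_j\langle H_j,c_j\rangle+\frac14\sum_j|H_j|^2\Big)\,.
\end{multline*}
By Lemma \ref{gb} and \eqref{alg1},
$$
\frac34\int_M|H|^2=N\,Q(M)+\int_M\Big(\big|T-\tfrac12r\big|^2+\sum_j|c_j|^2\Big)\,.
$$
The terms containing $c_j$ and $H_j$ now add up to $\sum_j|c_j+\frac12H_j|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{manifold}]
The first inequality is clear. For the second, let $N$ be the number of positive terms in the sum. We may assume that $N\ge1$. Let $\psi_1,\dots,\psi_N$ be orthonormal eigenspinors for $\lambda_1^+,\dots,\lambda_N^+$. By \eqref{lowerf},
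\begin{equation}\label{boundZ}
\int_M\big|(D_A\Psi)f^{-1/2}\big|^2\le\frac1{G_0}\int_M|D_A\Psi|^2=\frac1{G_0}\sum_{j=1}^N\lambda_j^+\,.
\end{equation}
Since the right side of \eqref{eq:main} is nonnegative, the theorem follows.
\end{proof}


\section{Proof of Theorem \ref{sphere}}

On $\Sp^4\subset\R^5$ we have $R=12$, $r=0$ and $|\Sp^4|=8\pi^2/3$, so $Q(\Sp^4)=8\pi^2$. The Green's function of $-\Delta+2$ is $(4\pi^2)^{-1}|x-y|^{-2}$, so $G_0=(16\pi^2)^{-1}$. Hence \eqref{riesz} is a special case of Theorem \ref{manifold}.

If (c) holds, then the index formula \eqref{index}, applied to $E_+$ and $E_-$ separately, gives $n_\pm\ge(8\pi^2)^{-1}\int|F^\pm|^2$. This proves (b). In view of \eqref{riesz}, (b) implies (a).

It remains to derive (c) from (a), and we may take the upper sign. If no term in the sum is positive, then $F^+=0$ and we take $E_-=E$. Otherwise let $\Psi$ be as in the proof of Theorem \ref{manifold}. Then the right side of \eqref{eq:main} vanishes and \eqref{boundZ} is an equality. The Green's function exceeds $G_0$ except at antipodal points, so $f-G_0$ is positive definite everywhere. It follows that
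$$
D_A\Psi=0\,,\qquad X=0\,,\qquad T=0\,,\qquad B_j=K_j\,.
$$
The first equation means that $\Pi Y=Y$. The second then says that $Y=2\,\Pi(va)$, that is,
\begin{equation}\label{parallel}
\nabla_\mu\Psi=2\Psi f^{-1}\nabla_\mu f-\tfrac12\gamma_\mu\gamma_\nu\Psi f^{-1}\nabla_\nu f\,.
\end{equation}

In each fiber define
$$
E_+=\ran v_1+\ran v_2\,,\qquad E_-=E_+^\perp=\ker v_1^*\cap\ker v_2^*\,.
$$
Let $e$ be a parallel section of $E$ along a curve. By \eqref{parallel}, the contraction $e^*\Psi$, which is a map from $\C^N$ to $S^+$, solves a homogeneous linear differential equation along the curve. If it vanishes at one point, it vanishes identically. Thus $E_-$ is invariant under parallel transport, and $E_+$ and $E_-$ are parallel subbundles. By \eqref{defHK}, $B_j=K_j$ vanishes on $E_-$, so $F^+=0$ there.

To show that $F^-=0$ on $E_+$, put $h=f^{-1}$ and $\chi=\Psi h$. From \eqref{parallel} we obtain
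$$
\nabla_\mu\chi=-\Psi\nabla_\mu h+\tfrac12\gamma_\mu\gamma_\nu\Psi\nabla_\nu h=-\tfrac12\gamma_\nu\gamma_\mu\Psi\,\nabla_\nu h\,.
$$
Also, since $T=0$,
$$
\nabla_\kappa\nabla_\nu h=-f^{-1/2}(b_{\kappa\nu}-a_\kappa a_\nu-a_\nu a_\kappa)f^{-1/2}=\tfrac14\,\delta_{\kappa\nu}\,\Delta h\,.
$$
Consequently,
\begin{equation}\label{second}
\nabla_\kappa\nabla_\mu\chi=-\tfrac12\gamma_\nu\gamma_\mu(\nabla_\kappa\Psi)\nabla_\nu h-\tfrac18\gamma_\kappa\gamma_\mu\Psi\,\Delta h\,.
\end{equation}

Let $\omega$ be an anti-self-dual two-form at some point, and put $\Omega=\omega_{\kappa\mu}\gamma_\kappa\gamma_\mu$. By \eqref{gammas}, $\Omega$ vanishes on $S^+$. Since $[\gamma_\kappa,\Omega]=4\omega_{\kappa\mu}\gamma_\mu$ and $D_A\Psi=0$, we have
$$
4\,\omega_{\kappa\mu}\gamma_\mu\nabla_\kappa\Psi=\gamma_\kappa\,\Omega\,\nabla_\kappa\Psi-\Omega\,\gamma_\kappa\nabla_\kappa\Psi=0\,.
$$
Contracting \eqref{second} with $\omega_{\kappa\mu}$ therefore gives $\omega_{\kappa\mu}[\nabla_\kappa,\nabla_\mu]\chi=0$. The commutator is the sum of $-iF_{\kappa\mu}$ and the curvature of the spinor bundle. On the round sphere the latter is a constant multiple of $[\gamma_\kappa,\gamma_\mu]$, so it contributes a multiple of $\Omega\chi=0$. We conclude that $\omega_{\kappa\mu}F_{\kappa\mu}\chi=0$ for every anti-self-dual $\omega$. The ranges of the two spinor components of $\chi$ span $E_+$, and hence $F^-=0$ on $E_+$. \qed


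\section{Proof of Theorem \ref{flat}}

Zero modes need not survive when $A$ is smoothed. Small eigenvalues do, and this lets us deduce the theorem from \eqref{riesz}.

First, a weak solution that belongs to $L^p$ for one $p\in(4/3,\infty)$ belongs to all these spaces. For $m=1$ this is shown in \cite[Theorem 2.1 and Section 6]{FL}, and we recall a version of the argument that applies to any $m$. Let $\Gamma$ be the fundamental solution of $-i\gamma\cdot\nabla$, which is homogeneous of degree $-3$. By the inequalities of H\"older and Hardy--Littlewood--Sobolev, the operator $\mathcal K_A\psi=\Gamma*(\gamma\cdot A\,\psi)$ has norm at most $C_q\|A\|_4$ on $L^q$ for $4/3<q<\infty$. If $\psi\in L^p$ is a solution, then $\psi-\mathcal K_A\psi$ is harmonic and in $L^p$, hence zero.

Fix $q\in(4/3,\infty)$ with $1/q\ge1/p-1/4$. Write $A=A'+A''$, where $A'$ is bounded with compact support and $\mathcal K_{A''}$ has norm less than one on both $L^p$ and $L^q$. Then $\mathcal K_{A'}\psi\in L^p\cap L^q$, and the Neumann series for $\psi=(1-\mathcal K_{A''})^{-1}\mathcal K_{A'}\psi$ converges in both spaces. Thus $\psi\in L^q$, and finitely many such steps reach every exponent in $(4/3,\infty)$.

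Next we pass to the sphere. Let $J(x)=2/(1+|x|^2)$. Under stereographic projection, with the usual identification of spinor bundles, the spinor $\tilde\psi=J^{-3/2}\psi$ satisfies
\begin{equation}\label{conformal}
D_A^{\Sp^4}\tilde\psi=J^{-5/2}D_A^{\R^4}\psi\,.
\end{equation}
The $L^{8/3}$ norm of a spinor, the $L^4$ norm of a one-form and the $L^2$ norm of a two-form are preserved. So if $\psi$ is a zero mode, then $\tilde\psi\in L^{8/3}(\Sp^4)$ solves the Dirac equation away from the pole. It also solves it across the pole, because cutoff functions that remove a ball of radius $\varepsilon$ have gradients tending to zero in $L^{8/5}$. The integrability result, applied in the two opposite stereographic charts, shows that $\tilde\psi\in L^4(\Sp^4)$. Then $\gamma\cdot A\,\tilde\psi\in L^2$, and $\tilde\psi\in H^1(\Sp^4)$ by elliptic regularity.

Finally we approximate the field. Since $A\in L^4$ and $F\in L^2$, we have $dA\in L^2$. If $\eta$ is a cutoff function equal to one on the unit ball, then
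$$
\|d(\eta(\cdot/\rho))\wedge A\|_2\le\|\nabla\eta\|_4\,\|A\|_{L^4(|x|>\rho)}\to0\qquad\text{as }\rho\to\infty\,.
$$
By cutting off and mollifying we therefore find $A^{(n)}\in C_c^\infty(\R^4)$ with $A^{(n)}\to A$ in $L^4$ and $F^{(n)}\to F$ in $L^2$. For each zero mode of $A$ we have, on the sphere,
$$
\|D_{A^{(n)}}\tilde\psi\|_2\le C\,\|A^{(n)}-A\|_4\,\|\tilde\psi\|_4\to0\,.
$$
If $A$ has $N$ independent zero modes of chirality $\pm$, the variational principle shows that the eigenvalues $\lambda_1^\pm,\dots,\lambda_N^\pm$ belonging to $A^{(n)}$ tend to zero. In the limit, \eqref{riesz} gives $8\pi^2N\le\int|F^\pm|^2$. This proves \eqref{count}.

For the last assertion, take the direct sum of an $SU(2)$ instanton of charge $k$ \cite{ADHM} and its mirror image. The underlying bundle over $\Sp^4$ has rank four and vanishing second Chern class, so it is trivial. In a global smooth gauge the connection gives a potential in $L^4(\R^4)$. By \eqref{conformal} its zero modes decay like $|x|^{-3}$, and by Theorem \ref{sphere} there are $k$ of each chirality. The action is $16\pi^2k$. \qed


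\section{Is the constant optimal for magnetic fields?}

A magnetic field on $\Sp^4$ cannot be self-dual unless it vanishes, but it can be self-dual on one hemisphere and anti-self-dual on the other. When such a field is strong, its lowest Landau level supplies the small eigenvalues that we need.

\begin{proof}[Proof of Theorem \ref{abelian}]
On $\R^4$ let
$$
\alpha=\tfrac12(x_1dx_2-x_2dx_1+x_3dx_4-x_4dx_3)\,.
$$
The form $d\alpha$ is self-dual and $|d\alpha|^2=2$. The inversion $x\mapsto x/|x|^2$ is conformal, reverses the orientation and pulls $\alpha$ back to $|x|^{-4}\alpha$. Hence the field of $\min\{1,|x|^{-4}\}\,\alpha$ is anti-self-dual outside the unit ball, and its self-dual part has squared norm $\pi^2$.

Fix $0<\varepsilon<1/2$. By smoothing and cutting off the radial factor outside the ball, we find $\phi\in C_c^\infty(\R^4)$, equal to one on the ball, such that for every $t>0$ the potential $A=t\phi\alpha$ satisfies
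\begin{equation}\label{abelianaction}
\frac1{8\pi^2}\int|F^+|^2\le(1+\varepsilon)\,\frac{t^2}8\,.
\end{equation}

Let $\psi_0\in S^+$ be a unit spinor with $\sigma_3\psi_0=\psi_0$, and let $\mathcal L_t$ be the space of spinors
$$
\psi=p(x_1+ix_2,\,x_3+ix_4)\,e^{-t|x|^2/4}\,\psi_0\,,
$$
where $p$ is a polynomial of degree at most $(1-2\varepsilon)t/2-2$. Then
\begin{equation}\label{abeliandim}
\dim\mathcal L_t=(1-2\varepsilon)^2\,\frac{t^2}8+O(t)\,.
\end{equation}
In the unit ball, where $\nabla=d-it\alpha$, we have by \eqref{gammas}
$$
\gamma_\mu\nabla_\mu\psi=\gamma_1(\nabla_1+i\nabla_2)\psi+\gamma_3(\nabla_3+i\nabla_4)\psi=0\,.
$$

Suppose that $p$ is homogeneous of degree $k$. With respect to the probability measure proportional to $|\psi|^2dx$, the variable $t|x|^2/2$ has a Gamma distribution whose mean and variance equal $k+2\le(1-2\varepsilon)t/2$. Chebyshev's inequality gives
$$
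\int_{|x|^2>1-\varepsilon}|\psi|^2\,dx\le\frac2{\varepsilon^2t}\int_{\R^4}|\psi|^2\,dx\,.
$$
Homogeneous holomorphic polynomials of different degrees are orthogonal on every sphere centered at the origin, so this holds for all $\psi\in\mathcal L_t$.

Let $\eta$ be a smooth cutoff function supported in the unit ball and equal to one for $|x|^2\le1-\varepsilon$. Since $|D_A(\eta\psi)|=|\nabla\eta||\psi|$, we conclude that for large $t$ multiplication by $\eta$ is injective on $\mathcal L_t$ and
$$
\|D_A(\eta\psi)\|_2^2\le C_\varepsilon\,t^{-1}\|\eta\psi\|_2^2\qquad\text{for all }\psi\in\mathcal L_t\,.
$$
By \eqref{conformal}, and since $1\le J\le2$ on the ball, the same is true on the sphere. So $\lambda_j^+\le C_\varepsilon/t$ for $j\le\dim\mathcal L_t$. The theorem follows from \eqref{abelianaction} and \eqref{abeliandim} by taking first $\varepsilon$ small and then $t$ large.
\end{proof}


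\section{Proof of Theorem \ref{minmax}}

We begin with the lower bound. Consider a family with index $\xi$, and let $D_y$ be the Dirac operator of $A_y$ from positive to negative chirality. We recall how the index is defined in \cite[Part IV]{AS}. There are an integer $l$ and linear maps $\iota_y$ from $\C^l$ to the smooth spinors of negative chirality, depending smoothly on $y$, such that $(\psi,z)\mapsto D_y\psi+\iota_yz$ is onto for all $y$. The kernels of these maps form a vector bundle $V_1$ over $P$, and $\xi=[V_1]-[V_2]$ with $V_2=P\times\C^l$.

The homomorphism $\Theta_y(\psi,z)=z$ from $V_1$ to $V_2$ satisfies $\ker\Theta_y\cong\ker D_y$ and $\coker\Theta_y\cong\coker D_y$. Hence $n_++n_-\ge n(\xi)$ for some member of the family, and Theorem \ref{sphere} gives
$$
\mathcal W(\xi)\ge8\pi^2n(\xi)\,.
$$

For the upper bound we use the familiar fact that an instanton and an anti-instanton can annihilate at almost no extra cost.

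\begin{lemma}\label{annihilate}
Let $\varepsilon>0$. There are Hermitian bundles $I_+$ and $I_-$ over $\Sp^4$, of index $1$ and $-1$, and a smooth path $(\nabla^\tau)_{\tau\ge0}$ of unitary connections on $I_+\oplus I_-$ with the following properties. Every $\nabla^\tau$ has action less than $2(8\pi^2+\varepsilon)$. For $\tau$ near zero, $\nabla^\tau$ is a fixed direct sum of connections on $I_+$ and $I_-$, each of action less than $8\pi^2+\varepsilon$. For $\tau\ge1$ it is flat.
\end{lemma}

\begin{proof}
Identify the sphere without its poles conformally with $\R\times SU(2)$, and let $\vartheta=u^{-1}du$ be the Maurer--Cartan form of $SU(2)$. For a smooth Hermitian matrix function $q$ on $\R$, the connection $d+q(t)\otimes\vartheta$ has curvature $q'\otimes dt\wedge\vartheta+(q^2-q)\otimes\vartheta\wedge\vartheta$ and action
$$
12\pi^2\int_\R\tr\left((q')^2+4(q-q^2)^2\right)dt\,.
$$
If $q$ equals a constant projection near each end, the connection is flat there, and its parallel sections define an extension across the poles.

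The scalar function $(1+e^{-2t})^{-1}$ gives the instanton of \cite{BPST}, for a suitable orientation, and has action $8\pi^2$. Cutting it off, we find a smooth function $k$ and $L>0$ such that $k=0$ on $(-\infty,-L]$, $k=1$ on $[L,\infty)$, and the action of $k$ is less than $8\pi^2+\varepsilon$.

We start from
$$
q(t)=\diag\big(k(L+1+t),\ k(L+1-t)\big)\,,
$$
whose two entries define $I_+$ and $I_-$. This matrix is the identity for $|t|\le1$. We may therefore conjugate it on $t\ge0$ by a constant rotation, leaving it unchanged on $t\le0$, without affecting its smoothness or its action. Letting the angle increase from $0$ to $\pi/2$, we arrive at $\diag(k(\theta-|t|),1)$ with $\theta=L+1$. Now we decrease $\theta$ to $-L$. The action stays at most twice that of $k$, and the final matrix $\diag(0,1)$ gives a flat connection.

Convolution in $t$ with a fixed, sufficiently narrow mollifier removes the corner at $t=0$ and preserves the strict bounds on the action. We parametrize the path smoothly by $\tau\in[0,1]$, so that it is constant near the endpoints. The extended bundles form a smooth bundle over $[0,1]\times\Sp^4$, so they can all be identified with $I_+\oplus I_-$, in a way that does not depend on $\tau$ near the endpoints.
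\end{proof}

Let $\Theta:V_1\to V_2$ attain the minimum $n(\xi)$, and choose Hermitian metrics on $V_1$ and $V_2$. By compactness of $P$, after multiplying $\Theta$ by a large constant we may assume that $|\Theta_y|\oplus|\Theta_y^*|$ has at most $n(\xi)$ eigenvalues in $[0,1)$ for every $y$. Any family on the bundle
$$
(V_1\boxtimes I_+)\oplus(V_2\boxtimes I_-)\longrightarrow P\times\Sp^4
$$
has index $[V_1]-[V_2]=\xi$.

We define $A_y$ by means of a singular value decomposition of $\Theta_y$. For each pair of singular vectors with $\Theta_ye=\tau e'$ and $\tau>0$, we put the connection $\nabla^\tau$ on $(e\otimes I_+)\oplus(e'\otimes I_-)$. On $\ker\Theta_y\otimes I_+$ and $\ker\Theta_y^*\otimes I_-$ we use the summands of $\nabla^0$.

To see that this is well defined and smooth in $y$, let $C_{11}(\tau)$, $C_{21}(\tau)$ and $C_{22}(\tau)$ be the blocks of $\nabla^\tau-\nabla^0$; the fourth is determined by unitarity. Then $A_y$ differs from the direct sum connection by the blocks
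$$
C_{11}(|\Theta_y|)\,,\qquad \Theta_y|\Theta_y|^{-1}C_{21}(|\Theta_y|)\,,\qquad C_{22}(|\Theta_y^*|)\,.
$$
These are smooth in $y$, because the $C_{ij}$ vanish near $\tau=0$. By Lemma \ref{annihilate}, the action of $A_y$ is at most $(8\pi^2+\varepsilon)\,n(\xi)$. Since $\varepsilon$ is arbitrary, $\mathcal W(\xi)\le8\pi^2n(\xi)$. \qed


\section{Some open problems}

Our results are confined to four dimensions. In three dimensions, the theorem of Wang and Zhang \cite{WZ} says that a magnetic field with a zero mode satisfies $\|B\|_{3/2}\ge4S_3$, where $S_3$ is the Sobolev constant. It is natural to ask whether $N$ zero modes force
$$
\|B\|_{3/2}\ge4S_3\,N^{2/3}\,.
$$
We do not know the answer. The conformally natural choice of $f$ there is $(-\Delta)^{-1/2}\Psi^*\Psi$, which extends harmonically to a half-space in $\R^4$. The positive commutator term then lives in the half-space and the indefinite one on its boundary, and we have not been able to compare them.

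Theorem \ref{abelian} produces small eigenvalues, but not exact zero modes. For magnetic fields on $\R^4$ it therefore remains open whether the constant in \eqref{count}, as opposed to the one in \eqref{riesz}, can be lowered.

Finally, the factor $3/2$ in \eqref{riesz} comes from replacing the Green's function by its minimum in \eqref{boundZ}, and we have no reason to think that it is optimal. It would be interesting to find the smallest factor for which \eqref{riesz} holds in every rank.


\appendix

\section{Two algebraic identities}\label{algebra}

Identities of the following kind are standard in connection with the ADHM equations. We include the short proofs.

\begin{proof}[Proof of \eqref{alg1}]
Each commutator $[a_\mu,a_\nu]$ with $\mu<\nu$ occurs, up to sign, exactly once in \eqref{defc}, and it is anti-Hermitian. So the difference between the two sides of \eqref{alg1} is
$$
-2\tr\big([a_2,a_3][a_1,a_4]+[a_3,a_1][a_2,a_4]+[a_1,a_2][a_3,a_4]\big)\,.
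$$
By cyclicity of the trace this equals
$$
-2\tr\Big(\big([[a_2,a_3],a_1]+[[a_3,a_1],a_2]+[[a_1,a_2],a_3]\big)\,a_4\Big)\,,
$$
which vanishes by the Jacobi identity.
\end{proof}

\begin{proof}[Proof of \eqref{alg2}]
Let $\sigma_0$ be the identity matrix and extend \eqref{defHK} to $j=0$, so that $H_0=H$. The matrices $\sigma_0/\sqrt2,\dots,\sigma_3/\sqrt2$ form an orthonormal basis of the $2\times2$ matrices. Therefore
\begin{align*}
\sum_{j=0}^3|H_j|^2&=2\sum_{\alpha,\alpha'}|v_\alpha^*v_{\alpha'}|^2=2\sum_{\alpha,\alpha'}\tr\big(v_\alpha v_\alpha^*\,v_{\alpha'}v_{\alpha'}^*\big)=2|K_0|^2\,,\\
\sum_{j=0}^3|K_j|^2&=2\sum_{\alpha,\alpha'}|v_{\alpha'}v_\alpha^*|^2=2\sum_{\alpha,\alpha'}\tr\big(v_\alpha^*v_\alpha\,v_{\alpha'}^*v_{\alpha'}\big)=2|H|^2\,.
\end{align*}
Eliminating $|K_0|^2$ gives \eqref{alg2}.
\end{proof}


\begin{thebibliography}{99}

\bibitem{AC} Y. Aharonov and A. Casher, \emph{Ground state of a spin-1/2 charged particle in a two-dimensional magnetic field}, Phys. Rev. A \textbf{19} (1979), 2461--2462.

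\bibitem{ADHM} M. F. Atiyah, V. G. Drinfeld, N. J. Hitchin and Yu. I. Manin, \emph{Construction of instantons}, Phys. Lett. A \textbf{65} (1978), 185--187.

\bibitem{AJ} M. F. Atiyah and J. D. S. Jones, \emph{Topological aspects of Yang--Mills theory}, Comm. Math. Phys. \textbf{61} (1978), 97--118.

\bibitem{AS} M. F. Atiyah and I. M. Singer, \emph{The index of elliptic operators}, Part III, Ann. of Math. \textbf{87} (1968), 546--604; Part IV, ibid. \textbf{93} (1971), 119--138.

\bibitem{BE} A. A. Balinsky and W. D. Evans, \emph{On the zero modes of Pauli operators}, J. Funct. Anal. \textbf{179} (2001), 120--135.

\bibitem{BEL} A. A. Balinsky, W. D. Evans and R. T. Lewis, \emph{Sobolev, Hardy and CLR inequalities associated with Pauli operators in $\R^3$}, J. Phys. A \textbf{34} (2001), L19--L23.

\bibitem{BPST} A. A. Belavin, A. M. Polyakov, A. S. Schwartz and Yu. S. Tyupkin, \emph{Pseudoparticle solutions of the Yang--Mills equations}, Phys. Lett. B \textbf{59} (1975), 85--87.

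\bibitem{CGH} D. M. J. Calderbank, P. Gauduchon and M. Herzlich, \emph{Refined Kato inequalities and conformal weights in Riemannian geometry}, J. Funct. Anal. \textbf{173} (2000), 214--255.

\bibitem{CG} E. Corrigan and P. Goddard, \emph{Construction of instanton and monopole solutions and reciprocity}, Ann. Physics \textbf{154} (1984), 253--279.

\bibitem{EeSa} J. Eells and J. H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. \textbf{86} (1964), 109--160.

\bibitem{FL} R. L. Frank and M. Loss, \emph{Which magnetic fields support a zero mode?}, J. Reine Angew. Math. \textbf{788} (2022), 1--36; arXiv:2012.13646.

\bibitem{FL2} R. L. Frank and M. Loss, \emph{A sharp criterion for zero modes of the Dirac equation}, arXiv:2201.03610.

\bibitem{FLL} J. Fr\"ohlich, E. H. Lieb and M. Loss, \emph{Stability of Coulomb systems with magnetic fields. I. The one-electron atom}, Comm. Math. Phys. \textbf{104} (1986), 251--270.

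\bibitem{Fry} M. P. Fry, \emph{Nonperturbative quantization of the electroweak model's electrodynamic sector}, Phys. Rev. D \textbf{91} (2015), 085026.

\bibitem{Gu} M. J. Gursky, \emph{The Weyl functional, de Rham cohomology, and K\"ahler--Einstein metrics}, Ann. of Math. \textbf{148} (1998), 315--337.

\bibitem{GKS} M. J. Gursky, C. L. Kelleher and J. Streets, \emph{A conformally invariant gap theorem in Yang--Mills theory}, Comm. Math. Phys. \textbf{361} (2018), 1155--1167.

\bibitem{GKS2} M. J. Gursky, C. L. Kelleher and J. Streets, \emph{Index-energy estimates for Yang--Mills connections and Einstein metrics}, Comm. Math. Phys. \textbf{376} (2020), 117--143.

\bibitem{Hi} O. Hijazi, \emph{A conformal lower bound for the smallest eigenvalue of the Dirac operator and Killing spinors}, Comm. Math. Phys. \textbf{104} (1986), 151--162.

\bibitem{tH} G. 't Hooft, \emph{Computation of the quantum effects due to a four-dimensional pseudoparticle}, Phys. Rev. D \textbf{14} (1976), 3432--3450.

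\bibitem{JB} J. Julio-Batalla, \emph{Spinor inequality for magnetic fields on spin manifolds}, arXiv:2603.23218.

\bibitem{Ko} U. Koschorke, \emph{Infinite dimensional $K$-theory and characteristic classes of Fredholm bundle maps}, Proc. Sympos. Pure Math. \textbf{15}, Amer. Math. Soc., 1970, 95--133.

\bibitem{LM} H. B. Lawson and M.-L. Michelsohn, \emph{Spin Geometry}, Princeton University Press, 1989.

\bibitem{LY} M. Loss and H.-T. Yau, \emph{Stability of Coulomb systems with magnetic fields. III. Zero energy bound states of the Pauli operator}, Comm. Math. Phys. \textbf{104} (1986), 283--290.

\bibitem{Os} H. Osborn, \emph{Calculation of multi-instanton determinants}, Nuclear Phys. B \textbf{159} (1979), 497--511.

\bibitem{Ta0} C. H. Taubes, \emph{Path-connected Yang--Mills moduli spaces}, J. Differential Geom. \textbf{19} (1984), 337--392.

\bibitem{Ta} C. H. Taubes, \emph{A framework for Morse theory for the Yang--Mills functional}, Invent. Math. \textbf{94} (1988), 327--402.

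\bibitem{WZ} G. Wang and M. Zhang, \emph{The sharp curl--Sobolev inequality}, arXiv:2607.23827.

\bibitem{WZ2} G. Wang and M. Zhang, \emph{Another sharp criterion for Dirac zero modes}, arXiv:2609.34958.

\end{thebibliography}

\end{document}
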